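\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{defn}[tm]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\oh}{\mathcal O}
\newcommand{\cf}{\mathcal F}
\newcommand{\cx}{\mathcal X}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}
\title{The Enumerative Geometry of Curves in Projective Space Depends on the Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the number of Brill--Noether curves of degree $d$ and genus $g$ in $\PP^r$, $r\ge 3$, meeting general linear spaces. In high genus this number depends on the characteristic, even when curves are counted with multiplicity. For example, there are strictly fewer space curves through $2d$ general points in characteristic $p$ than over $\CC$, as soon as $g$ and the Brill--Noether number exceed a constant times a fixed power of $\log p$. So no formula for these numbers holds in all characteristics beyond a polynomial in $d$ and $g$. In the same range, the space of curves has no smooth compactification over $\ZZ_{(p)}$ carrying a family of curves. In characteristic zero, every variety over $\Qb$ is dominated by an enumeratively meaningful divisor of degenerate curves, and for $r\ge 4$ such divisors appear in the first step of Vakil's specialization.
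\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This article is about the number of curves of degree $d$ and genus $g$ in $\PP^r$ that meet a given collection of general linear spaces. Kontsevich and Manin found a recursion for it in genus $0$ ([KM]), and Caporaso and Harris found one for plane curves of every genus ([CH]). Vakil treated genus $0$ and $1$ in every $\PP^r$ by moving the linear spaces into a hyperplane, and asked how far the method extends to higher genus ([V1]). Two other approaches have since been developed. Smooth compactifications of the space of curves exist in genus $1$ ([VZ]) and genus $2$ ([HLN], [BC]). Tropical methods count plane curves of any genus and rational curves in any dimension, in characteristic zero and in large characteristic ([Mi], [T]).

We show that for $r\ge 3$ none of these approaches has a characteristic-free extension to all genera, because the numbers themselves change with the characteristic. Put
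$$
e(d,g)=(r+1)d-(r-3)(g-1),\qquad \rho(d,g)=(r+1)d-rg-r(r+1).
$$
When $\rho\ge 0$, the nondegenerate curves with general moduli fill out one component of the Hilbert scheme, the \emph{Brill--Noether component}, of dimension $e=e(d,g)$. For $d\ge 2g-1$ it contains every smooth connected nondegenerate curve. Let $c=(c_1,\dots,c_t)$ satisfy $2\le c_i\le r$ and $\sum (c_i-1)=e$. For an algebraically closed field $k$, let $N_c(d,g;k)$ be the number of curves in this component that meet general linear spaces of codimensions $c_1,\dots,c_t$, counted with multiplicity (see Subsection \ref{count}).

\begin{tm}\label{main}
For each $r\ge 3$ there is a constant $\kappa$ with the following property. Let $p$ be a prime, and suppose that
\begin{equation}\label{range}
g\ge \kappa(\log p)^6,\qquad \rho(d,g)\ge \kappa(\log p)^{12}.
\end{equation}
If $r=3$, or if every $c_i$ equals $2$, then
$$
N_c(d,g;\Fb)<N_c(d,g;\CC).
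$$
\end{tm}

Take for instance space curves of degree $2g$ through $4g$ general points. Their number drops at every prime up to $\exp(\epsilon g^{1/12})$, for some $\epsilon>0$ and all large $g$. Hence no recursion, localization formula or tropical count gives the right answer both over $\CC$ and in all characteristics larger than a polynomial in $d$ and $g$.

Enumerative problems are known to lose solutions in small characteristic because several solutions coalesce (cf.\ [PT]). That would not change $N_c$. Here some of the curves become reducible modulo $p$, and the reducible curves cannot be smoothed in characteristic $p$.

The same phenomenon obstructs compactification. Vakil and Zinger did not expect a natural smooth model in arbitrary genus, since the space of maps from smooth curves already satisfies Murphy's law ([VZ], [V2]). That argument does not apply to the Brill--Noether component, whose interior is smooth when $d\ge 2g-1$. We prove the following.

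\begin{tm}\label{nosmooth}
Assume \eqref{range}, and let $R$ be a discrete valuation ring of characteristic $0$ and residue characteristic $p$. There is no smooth proper Deligne--Mumford stack $\cx$ over $R$, with geometrically connected generic fiber, that has a morphism to the space of Chow forms taking the generic fiber onto the image of the Brill--Noether component.
\end{tm}

Any proper flat family of curves over $\cx$ with a map to $\PP^r$ gives a morphism to the space of Chow forms. So the theorem covers resolutions of the Hilbert scheme and of the main component of the space of stable maps, and also spaces of maps from curves with worse singularities.

There is a counterpart in characteristic zero. The recursion of [V1] begins by marking the points where the curve meets a hyperplane $H$, together with one more point $q$. It then lists the components of the divisor $D_H$ on which $q\in H$. Only the \emph{enumeratively meaningful} components matter: those whose members are determined, up to finitely many choices, by the cycle in $\PP^r$ and the marked points. In genus $0$ and $1$ they are described by partitions of the numerical data. In high genus they can be arbitrarily complicated.

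\begin{tm}\label{wild}
Let $V$ be an irreducible variety over $\Qb$, and let $r\ge 3$. If $g$ and $\rho(d,g)$ are sufficiently large, then over $\Qb$:
\begin{enumerate}
\item[(a)] the Brill--Noether component contains an enumeratively meaningful prime divisor of singular curves with a dominant rational map to $V$;
\item[(b)] for $r\ge 4$, some enumeratively meaningful component of $D_H$ has a dominant rational map to $V$.
\end{enumerate}
\end{tm}

The proofs have two parts. In Section \ref{tails} we show that \emph{every} component of the Hilbert scheme of smooth curves of positive genus produces a boundary divisor of a Brill--Noether component of larger degree. If the original component exists only in characteristic $p$, the construction also produces an extra component of the reduction modulo $p$. We attach tails until a dimension count forces a node to be smoothed, an idea taken from the theory of combs ([Ko], II.7).

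In Section \ref{curves} we build smooth space curves whose deformations solve a prescribed system of equations. The passage from a von Staudt configuration to a surface, and then to a very ample curve, follows [V2], where the dimension of the ambient space is not controlled. To stay in $\PP^3$ we use differences of lines on a surface of high degree. Over $\CC$, Noether--Lefschetz loci of this kind were studied by Otwinowska and Dan ([O], [D]). We need an effective statement in mixed characteristic, and prove it directly. The three theorems are deduced in Section \ref{enum}.

\subsection{Notation and basic results}\label{basic}

Throughout, $r\ge3$, the field $k$ is algebraically closed, and $\Theta$ is the tangent bundle of $\PP^r$. We write $\Hilb$ for the Hilbert scheme of $\PP^r$ over $\ZZ$, and denote base change by a subscript.

From now on $R$ is a complete discrete valuation ring whose residue field is algebraically closed and contains $k$. Its fraction field $K$ may have any characteristic. A \emph{lifting} of $X\subset\PP^r_k$ is a flat closed subscheme of $\PP^r_R$ whose special fiber is the base change of $X$. Every specialization of points of a noetherian scheme is realized by such a ring, and both fields may be enlarged.

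Let $U=U_{d,g}\subset\Hilb$ be the open subscheme of smooth connected nondegenerate curves $C$ of degree $d$ and genus $g$ with $H^1(C,\Theta)=0$. Let $P$ be its scheme-theoretic closure. We use the following facts, which hold in every characteristic.

\begin{enumerate}
\item[B1.] Let $X\subset\PP^r_k$ be a connected nodal curve of degree $d$ and arithmetic genus $g$. Every component of $\Hilb_k$ through $X$ has dimension between $e$ and $e+h^1(N_X)$. If $k$ has characteristic $p$ and $\Lambda$ is its ring of Witt vectors, every component of $\Hilb_\Lambda$ through $X$ has dimension at least $e+1$ ([Ko], I.2.14--2.15).

\item[B2.] If moreover $H^1(X,\Theta)=0$, then at $X$ the scheme $\Hilb$ is smooth over $\ZZ$ of relative dimension $e$, and smooth over the deformation space of the abstract curve. In particular $X$ is smoothable (cf.\ [HH], \S1).

\item[B3.] If $\rho\ge0$, then $U_k$ is nonempty and irreducible, and its closure $\overline{U_k}$ is the Brill--Noether component. This summarizes the Brill--Noether, Gieseker--Petri and irreducibility theorems, since $H^1(C,\Theta)$ is dual to the kernel of the Petri map (see [LV], \S1 and [Vo], \S2).

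\item[B4.] If $r=3$, $\rho\ge0$ and $(d,g)\ne(5,2),(6,4)$, then some member of $U_k$ passes through $2d$ general points ([LV], Theorem 1.2).

\item[B5.] The Chow form is a morphism $\ch$ from $P$ to a projective space over $\ZZ$, and it separates distinct cycles ([KnM]).
\end{enumerate}

Thus for $\rho\ge 0$ the scheme $P$ is integral, projective and flat over $\ZZ$, with fibers of pure dimension $e$. The fiber $P_k$ contains $\overline{U_k}$ as a component of multiplicity one. In characteristic zero there are no others. We also use Kleiman's theorem that general translates meet in the expected dimension, and transversely in characteristic zero ([Kl]).

\section{Degenerations of Brill--Noether Curves}\label{tails}

In this section we attach tails to an arbitrary family of smooth curves, and find how many are needed to reach $P$.

\subsubsection{Example: Plane quartics in $\PP^3$}
Plane quartics form a component of dimension $17$, one more than expected. A quartic with one rational tail, of total degree $d$, moves in a family of dimension $4d$. This is the dimension of $U_{d,3}$, so the general such curve is not smoothable (cf.\ [HH]). With two tails the dimension is $4d-1$. By B1 this family is too small to be a component of the Hilbert scheme, so some node can be smoothed. When the tails have large degree, we will see that the whole curve can then be smoothed.

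\subsection{Notation and summary}

Let $S$ be an irreducible component of the scheme of smooth connected curves of degree $d_0$ and genus $g_0\ge1$ in $\PP^r_k$. Its \emph{excess} is $m=\dim S-e(d_0,g_0)$. The normal bundle of a member is a quotient of $\oh(1)^{r+1}$, so B1 gives
$$
0\le m\le (r+1)g_0.
$$
Put $\delta=2g_0+r$. We assume in this section that
\begin{equation}\label{large}
g\ge g_0,\qquad \rho(d,g)\ge (r+1)\bigl(d_0+((r+1)g_0+1)\delta\bigr).
\end{equation}
For $1\le l\le m+1$, set
$$
(d_1,g_1)=(d-d_0-(l-1)\delta,\ g-g_0),\qquad (d_i,g_i)=(\delta,0)\quad(2\le i\le l).
$$
Then $\rho(d_1-\delta,g_1)\ge0$. In particular $d_i\ge\delta$ for all $i\ge1$.

\begin{defn}
Let $F_l$ be the variety of tuples $(C(0),\dots,C(l),q_1,\dots,q_l)$ with $C(0)\in S$, and with $C(i)\in (U_{d_i,g_i})_k$ and $q_i\in C(0)\cap C(i)$ for $i\ge1$. Let $F_l^\circ$ be the open subset where
\begin{enumerate}
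\item[Y1.] the union $X=\bigcup C(i)$ is a nodal curve with exactly $l$ nodes, namely $q_1,\dots,q_l$, and
\item[Y2.] $H^1(C(i),\Theta(-2g_0q_i))=0$ for $1\le i\le l$.
\end{enumerate}
Let $Y_l(S)\subset\Hilb_k$ be the closure of the set of curves $X$ coming from $F_l^\circ$.
\end{defn}

We call $C(0)$ the \emph{core} and the other components the \emph{tails}. The curve $X$ has degree $d$ and arithmetic genus $g$, and the map $F_l^\circ\to\Hilb_k$ has finite fibers. Our aim is to show that $Y_{m+1}(S)$ lies in $P$, and that $Y_m(S)$ does so when $S$ exists only in characteristic $p$.

\subsection{Preliminary results}

\begin{lm}\label{dim}
The variety $F_l$ is irreducible of dimension $e+m-l$. Every member of $S$ is the core of a point of $F_l^\circ$.
\end{lm}

\begin{proof}
The universal curve over $(U_{d_i,g_i})_k$ is irreducible. Its map to $\PP^r$ is equivariant for $GL_{r+1}$, hence locally trivial with irreducible fiber. So $F_l$ is a fiber bundle with irreducible fiber over the $l$-fold fiber power of the universal curve over $S$. It is therefore irreducible, of dimension
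$$
\dim S+\sum_{i=1}^l\bigl(e(d_i,g_i)-(r-2)\bigr).
$$
Since $\sum_{i=0}^l e(d_i,g_i)=e+l(r-3)$, this is $e+m-l$.

The stabilizer of a point $q\in\PP^r$ acts transitively on the complement of $q$ and on the tangent directions at $q$. As $r\ge3$, a general translate of a pointed curve through $q$ meets a given curve only at $q$, and with a different tangent. So Y1 can be arranged for any core and any pointed tails.

It remains to find tails satisfying Y2. On a rational curve of degree $\delta$, the bundle $\Theta$ is a quotient of a sum of line bundles of degree $\delta$. Hence $H^1(\Theta(-D))=0$ whenever $\deg D\le 2g_0+1$. This settles the rational tails. For $C(1)$, attach such a rational curve at one point to a member of $(U_{d_1-\delta,g_1})_k$, and choose another point $q$ on the rational curve. Then $H^1(\Theta(-2g_0q))=0$ on the union. Smooth the pointed curve by B2, and apply semicontinuity.
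\end{proof}

\begin{lm}\label{twist}
Let $\cx\subset\PP^r_R$ be a lifting of a curve $X$ coming from $F_l^\circ$. If $\cx$ smooths at least one node, then its generic fiber lies in the closure of $U_K$.
\end{lm}

\begin{proof}
Suppose that $\cx$ has \'etale local equation $xy=\tau$ at $q_j$, where $0\ne\tau\in R$ and $x$ is a coordinate on $C(0)$. Define a Cartier divisor $D$ supported on $C(j)$ by $x=0$ near $q_j$, and by $\tau=0$ near the other points of $C(j)$. The bundle $\oh(D)$ restricts to $\oh(q_j)$ on $C(0)$ and to $\oh(-q_j)$ on $C(j)$. It is trivial on the other tails.

Let $M=\Theta\otimes\oh((2g_0-1)D)$, and consider
$$
0\to\bigoplus_{i\ge1}M|_{C(i)}(-q_i)\to M|_X\to M|_{C(0)}\to0.
$$
The left term has no $H^1$ by Y2. The right term is a quotient of a sum of line bundles of degree $d_0+2g_0-1$, so it has no $H^1$ either. Hence $H^1(X,M)=0$. On the generic fiber $M\cong\Theta$, so $H^1(\cx_K,\Theta)=0$. The curve $\cx_K$ is nodal and nondegenerate, and the lemma follows from B2.
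\end{proof}

If no node is smoothed, then separating the branches along the nodes shows that $\cx$ is a union of liftings of the $C(i)$, meeting as they do in $X$.

\subsection{Degenerations set-theoretically}

\begin{tm}\label{deg}
Assume \eqref{large}.
\begin{enumerate}
\item[(a)] The variety $Y_{m+1}(S)$ is a divisor in $\overline{U_k}$.
\item[(b)] Suppose that $k$ has characteristic $p$, and that some member of $S$ has no lifting to characteristic zero. Then $m\ge1$, and $Y_m(S)$ is an irreducible component of $P_k$ different from $\overline{U_k}$.
\end{enumerate}
\end{tm}

\begin{proof}
(a) Choose $X$ from $F_{m+1}^\circ$ whose core lies on only one component of $\Hilb_k$. Let $Z$ be a component of $\Hilb_k$ through $X$, and take a lifting $\cx$ whose generic fiber is the generic point of $Z$.

Suppose that $\cx$ smooths no node. The core of its generic fiber then lies in $S$, and the conditions on the tails are open, so $Z\subset Y_{m+1}(S)$. But $\dim Z\ge e$ by B1, while $\dim Y_{m+1}(S)=e-1$. So a node is smoothed, and Lemma \ref{twist} gives $Z\subset\overline{U_k}$. The curves $X$ we have used are dense in $Y_{m+1}(S)$, and (a) follows.

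(b) Let $\Lambda$ be the ring of Witt vectors of $k$. The curves that lift to characteristic zero are those in the closure of the generic fiber of $\Hilb_\Lambda$. So a general member of $S$ does not lift, and $\overline S$ is a component of $\Hilb_\Lambda$. By B1, $m\ge1$.

Choose $X$ from $F_m^\circ$ whose core lies on no other component of $\Hilb_\Lambda$. Let $Z$ be a component of $\Hilb_\Lambda$ through $X$, and take $\cx$ as before. If no node were smoothed, we would have $Z\subset Y_m(S)$. This is impossible, because now $\dim Z\ge e+1$ and $\dim Y_m(S)=e$. So $Z\subset P_\Lambda$ by Lemma \ref{twist}, and hence $Y_m(S)\subset P_k$.

Having dimension $e$, the variety $Y_m(S)$ is a component of $P_k$. Its general member is reducible, so it is not $\overline{U_k}$.
\end{proof}

\section{Space Curves and Systems of Equations}\label{curves}

In this section we construct the cores to which Theorem \ref{deg} will be applied.

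\subsubsection{Example: The equation $p=0$}\label{chain}
The binary expansion of a prime $p$ gives a sequence $1=n_0,n_1,\dots,n_t=p$, with $t\le2\log_2p$, in which each term is $n_{i-1}+n_{i-1}$ or $n_{i-1}+1$. Read modulo $p$, these are $t$ additive relations among $t+1$ elements of $\mathbb F_p$. A map to a ring that preserves $0$, $1$ and these relations sends $n_i$ to $n_i\cdot1$. Since $n_t=0$ in $\mathbb F_p$, the ring has characteristic $p$.

\subsection{Notation and summary}

A \emph{system} over $k$ is a finite set $I\subset k$ containing $0$ and $1$, with a list of true relations $x+y=z$ or $xy=z$ among its elements. Its \emph{size} $\sigma$ is $|I|$ plus the number of relations. A \emph{solution} in $R$ is a map $\alpha:I\to R$ that lifts the inclusion and preserves $0$, $1$ and the listed relations. We regard $\PP^3$ as a coordinate subspace of $\PP^r$.

\begin{tm}\label{core}
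For every system there is an irreducible family $\cf$ of smooth connected curves in $\PP^3_k$, of degree $d_0$ and genus $g_0$, with the following properties.
\begin{enumerate}
\item[(a)] We have $d_0<g_0\le\kappa_0\sigma^6$, for an absolute constant $\kappa_0$.
\item[(b)] Some member of $\cf$ passes through $2d_0$ general points of $\PP^3$.
\item[(c)] Every lifting in $\PP^r_R$ of a member of $\cf$ gives a solution of the system in a finite extension of $R$.
\end{enumerate}
If the upper bound in (a) is dropped, we may also require:
\begin{enumerate}
\item[(d)] If the generic fiber of the lifting is defined over a subfield $K_0\subset K$ of characteristic zero, then the solution takes values in $K_0$.
\end{enumerate}
\end{tm}

A \emph{configuration} is a pair $(A,B)$ of curves in $\PP^3$ with no common component, each a union of at least two pairwise skew lines. The curve $A\cup B$ is then nodal. Put
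$$
a=\deg A,\quad b=\deg B,\quad s=\max(a,b),\quad n=40s^2,\quad \phi(t)=\tbinom{t+3}{3}.
$$
We will encode the system in a configuration and choose a smooth surface $\Sigma\supset A\cup B$ of degree $n$, with hyperplane class $h$. The members of $\cf$ will be the smooth curves in $|2nh+A-B|$.

\subsection{Configurations of lines}

\begin{pr}\label{lines}
For every system there is a configuration with $s\le21\sigma$ and the following property. Suppose that its lines are lifted to $R$ so that lines which meet continue to meet. Then the system has a solution in $R$, whose values lie in any subfield of $K$ over which each lifted line of $B$ is defined.
\end{pr}

\begin{proof}
\emph{Step 1: Points in the plane.} This is von Staudt's construction. Take the point $o=[1:0:0]$ and, for $x\in I$, the points
$$
\pi_1(x)=[x:1:0],\quad \pi_2(x)=[x:0:1],\quad \pi_3(x)=[x:1:1],\quad \pi_4(x)=[0:x:-1].
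$$
Add to the list the relations $x+0=x$, $0+x=x$ and $1\cdot x=x$. Record the collinear triples
\begin{gather*}
(o,\pi_1(0),\pi_1(x)),\quad (o,\pi_2(0),\pi_2(x)),\\
(o,\pi_3(1),\pi_3(x)),\quad (\pi_1(0),\pi_2(0),\pi_4(x)).
\end{gather*}
Record also $(\pi_1(x),\pi_2(y),\pi_3(z))$ for each listed relation $x+y=z$, and $(\pi_1(x),\pi_4(y),\pi_2(z))$ for each listed relation $xy=z$. In both cases collinearity is equivalent to the relation. There are at most $4\sigma+1$ points and $7\sigma$ triples.

Suppose that the points are lifted to $R$ with the recorded triples collinear. Choose coordinates in which the lifts of $o$, $\pi_1(0)$, $\pi_2(0)$, $\pi_3(1)$ form the standard frame. The displayed triples show that the lift of $\pi_i(x)$ has the form $\pi_i(\alpha_i(x))$, with $\alpha_1(0)=\alpha_2(0)=0$ and $\alpha_3(1)=1$. The added relations give $\alpha_1=\alpha_2=\alpha_3=\alpha_4$. The remaining triples say that this map is a solution.

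\emph{Step 2: The lines of $B$.} Choose new coordinates in which our points lie in the affine plane, with no two on a horizontal or vertical line. Identify a point $(x_1,x_2)$ with the diagonal matrix $X$ having these entries. In $\PP(k^2\oplus k^2)$, let
$$
B_X=\{(w,Xw)\},\qquad B_\infty=\{(0,w)\}.
$$
Differences of distinct matrices $X$ are invertible, so these lines are pairwise skew. Let $B$ be their union.

\emph{Step 3: The lines of $A$.} Let $X,Y,Z$ be a recorded triple of distinct points. For $[w]\in\PP^1$, the line $A_w$ spanned by $(w,Xw)$ and $(0,(Y-X)w)$ meets $B_X$, $B_Y$, $B_Z$ and $B_\infty$. The $A_w$ form one ruling of a smooth quadric, and $B_\infty$ belongs to the other. For each triple in turn, add three general lines $A_w$ to $A$.

A previously chosen line cannot meet infinitely many $A_w$. Otherwise it would belong to the ruling of $B_\infty$, although it meets $B_\infty$ in a single point. So the lines of $A$ are pairwise skew. None of them is a line of $B$, and $s\le 21\sigma$.

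\emph{Step 4: Lifting.} A lift of $B_\infty$ has the form $\{(Mw,w)\}$, where $M$ reduces to zero. After the substitution $(w_1,w_2)\mapsto(w_1-Mw_2,w_2)$ we may assume that $M=0$. The lift of $B_X$ is then the graph of a matrix $\tilde X$ over $R$ reducing to $X$.

Consider a line over $K$ meeting the lifts of $B_\infty$, $B_X$, $B_Y$ and $B_Z$. If it is spanned by $(0,w')$ and $(w,\tilde Xw)$, then $(\tilde Y-\tilde X)w$ and $(\tilde Z-\tilde X)w$ are multiples of $w'$. So $w$ is an eigenvector of $(\tilde Y-\tilde X)^{-1}(\tilde Z-\tilde X)$. Three skew lines give three pairwise independent eigenvectors, so this matrix is scalar. The diagonal entries of the matrices $\tilde X$ therefore lift the points of Step 1 and keep the recorded triples collinear. The resulting solution is obtained from the lifted lines of $B$ by rational operations.
\end{proof}

\subsection{Surfaces containing a configuration}

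Fix a configuration. Unions of planes generate $\mathcal I_{A\cup B}(2s)$. Since $n>2s$, being singular at a point $x$ imposes $4$, $2$ or $1$ conditions on a surface of degree $n$ containing $A\cup B$, according as $x$ is off the curve, a smooth point of it, or a node. These loci have dimensions $3$, $1$ and $0$, so the general such surface is smooth. Let $\Sigma$ be any smooth one, and let $E=\oh_\Sigma(A-B)$. A line on $\Sigma$ has self-intersection $2-n$.

\begin{lm}\label{coh}
\begin{enumerate}
\item[(a)] $H^1(E(t))=0$ for $t\ge n+s-3$, and $E(2n)$ is very ample.
\item[(b)] Let $(\tilde\Sigma,\tilde E)$ be the geometric generic fiber of a lifting of $(\Sigma,E)$. For $s\le t\le n-4-s$,
$$
\phi(t)-s(t+1)-s^2\le h^0(\tilde E^{\pm1}(t))\le\phi(t).
$$
\end{enumerate}
\end{lm}

\begin{proof}
Given two skew lines, the linear forms vanishing on one restrict isomorphically to the linear forms on the other. Taking products, we see that forms of degree $t\ge b-1$ surject onto $H^0(\oh_B(t))$. For such $t$ we get $H^1(\oh_\Sigma(th-B))=0$. If also $t<n$, then $h^0(\oh_\Sigma(th-B))=\phi(t)-b(t+1)$. In the sequence
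$$
0\to\oh_\Sigma(th-B)\to E(t)\to E(t)|_A\to0,
$$
the last term has degree between $t+2-n-b$ and $t+2-n$ on each line. This gives the vanishing in (a).

The system $|bh-B|$ has no base points. The same holds for $|A+(n-2)h|$, because this class is trivial on $A$ and $H^1(\oh_\Sigma(n-2))=0$. Adding both to $(n+2-b)h$ shows that $E(2n)$ is very ample.

For (b), put $t'=n-4-t$. The sequence gives $h^0(E(t))=\phi(t)-b(t+1)$. By symmetry and Serre duality, $h^2(E(t))=\phi(t')-a(t'+1)$. Since $(A-B)^2=-(n-2)(a+b)-2A\cdot B$, Riemann--Roch gives
$$
\chi(E(t))=\phi(t)+\phi(t')-b(t+1)-a(t'+1)-A\cdot B.
$$
By semicontinuity, $\chi(E(t))-h^2(E(t))\le h^0(\tilde E(t))\le h^0(E(t))$. As $A\cdot B\le s^2$, this is the claim for $\tilde E$. Exchange $A$ and $B$ to get it for $\tilde E^{-1}$.
\end{proof}

For a divisor $D=\sum x_i\Gamma_i$ with distinct integral $\Gamma_i$, write $\|D\|=\sum|x_i|\deg\Gamma_i$.

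\begin{lm}\label{neg}
On a smooth surface of degree $n$ in $\PP^3$:
\begin{enumerate}
\item[(a)] if $0<\|D\|<n-1$, then $D^2<0$;
\item[(b)] if effective divisors $D_1$, $D_2$ share a component and $\deg D_1\deg D_2<n-1$, then $D_1\cdot D_2<0$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\Gamma\ne\Gamma'$ be integral curves of degrees $\gamma,\gamma'$. A general cone over $\Gamma$ does not contain $\Gamma'$, so $0\le\Gamma\cdot\Gamma'\le\gamma\gamma'$. Adjunction and the bound $p_a(\Gamma)\le\binom{\gamma-1}{2}$ give $\Gamma^2\le\gamma^2-(n-1)\gamma$. Expanding, we find $D^2\le\|D\|^2-(n-1)\|D\|$ in (a), and $D_1\cdot D_2\le\deg D_1\deg D_2-(n-1)$ in (b).
\end{proof}

\begin{pr}\label{NL}
Suppose that $E$ extends to a lifting $\Sigma_R\subset\PP^3_R$. After a finite extension of $R$, every line of $A\cup B$ lifts to a line in $\Sigma_R$, and lines which meet continue to meet. On the geometric generic fiber, the lifts $\tilde A$ and $\tilde B$ are the only effective divisors of degree at most $s$, without common component, such that $\tilde E\cong\oh(\tilde A-\tilde B)$.
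\end{pr}

\begin{proof}
Put $u=3s$ and $j=4u^2$. Both lie in the range of Lemma \ref{coh}(b), and $j+u<n$. Since $s(u+1)+s^2<\binom{u+2}{2}=\phi(u)-\phi(u-1)$, we have
\begin{equation}\label{many}
h^0(\tilde E^{\pm1}(u))>\phi(u-1).
\end{equation}

\emph{Step 1: A common factor.} Choose a nonzero section $\tau$ of $\tilde E^{-1}(u)$. For $t\le j$, multiplication by $\tau$ identifies $H^0(\tilde E(t))$ with a space $J_t$ of forms of degree $t+u$ in four variables. Write $J_u=G\cdot L$, where $G$ is a form and $L$ is a space of forms of degree $w$ with no common factor. By \eqref{many}, $w\ge u$. We claim that $w=u$.

Choose coprime $f_1,f_2\in L$. The space $J_j$ contains all $G(a_1f_1+a_2f_2)$ with $\deg a_i=j-u$. If $w>u$, it follows that
\begin{align*}
\dim J_j&\ge2\phi(j-u)-\phi(j-2u-1)\\
&=\phi(j)-u^2(j-u+2)+\tbinom{j-2u+2}{2}.
\end{align*}
Here $u^2(j-u+2)\le4u^4$, while $\binom{j-2u+2}{2}\ge\frac92u^4$. So $\dim J_j>\phi(j)$, contrary to Lemma \ref{coh}(b).

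\emph{Step 2: Divisors of small degree.} Now $\deg G=u$, so $G/\tau$ is a rational section of $\tilde E$. Write its divisor as $\tilde A-\tilde B$, with $\tilde A$ and $\tilde B$ effective and without common component. For $f\in L$ the section $fG/\tau$ is regular, so $f$ vanishes on the scheme $\tilde B$. By \eqref{many}, the Hilbert function of $\tilde B$ in degree $u$ is less than $\binom{u+2}{2}$.

The first difference of this Hilbert function in degree $t$ is at least the Hilbert function of a general plane section, hence at least $\min(t+1,\deg\tilde B)$. Summing over $0\le t\le u$ gives $\deg\tilde B\le u=3s$. Therefore $\deg\tilde A=\deg\tilde B+a-b\le4s$.

\emph{Step 3: Specialization.} After a finite extension of $R$, the divisors $\tilde A$ and $\tilde B$ are defined over $K$. Their closures in the regular scheme $\Sigma_R$ are Cartier. Let $A'$ and $B'$ be their special fibers. The divisor $D=A'-B'-A+B$ is linearly equivalent to zero, and $\|D\|\le9s$. By Lemma \ref{neg}(a), $D=0$. Also $A'\cdot B'=\tilde A\cdot\tilde B\ge0$ and $\deg A'\deg B'\le12s^2$, so $A'$ and $B'$ share no component by Lemma \ref{neg}(b). Hence $A'=A$ and $B'=B$.

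Since $R$ is complete, a lifting of a disjoint union of lines is a disjoint union of lines. Intersection numbers are constant in the family, so the incidences persist. The uniqueness follows from Lemma \ref{neg}(a), applied on $\tilde\Sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{core}}

Take the configuration of Proposition \ref{lines}. Let $\cf$ be the family of smooth curves $C\in|E(2n)|$, as $\Sigma$ ranges over the smooth surfaces of degree $n$ containing $A\cup B$. By Lemma \ref{coh}(a), such curves exist and are connected. The bundle $E(2n)$ has no higher cohomology, so they are parametrized by an open subset of a projective bundle over the space of surfaces. Hence $\cf$ is irreducible.

(a) We have $d_0=2n^2+a-b$ and
$$
2g_0-2=6n^3-8n^2+(5n-4)(a-b)+(A-B)^2.
$$
So $d_0<2n^3\le g_0\le3n^3$, where $n=40s^2$ and $s\le21\sigma$.

(b) Suppose that a linear system of dimension at least $N$ has a smooth connected member. Then $N$ general points of that member impose independent conditions on the system. The pairs consisting of an independent $N$-tuple and a member through it form a projective bundle. As smoothness is open, $N$ general points of the ambient variety lie on a smooth member.

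Apply this first to the surfaces of degree $n$ containing $A\cup B$, and then to $|E(2n)|$ on each smooth one. These systems have dimensions at least $\phi(n)-2s(n+1)-1$ and $\phi(n-1)-1$. Both numbers exceed $4n^2+2s\ge2d_0$.

(c) For $i=1$ and $i=n$, the group $H^1(\oh_\Sigma(ih-C))$ is dual to $H^1(E(3n-4-i))$, which vanishes by Lemma \ref{coh}(a). Also $ih-C$ has negative degree. So $H^0(\oh_\Sigma(i))\cong H^0(\oh_C(i))$. In particular
$$
h^0(\oh_C(1))=4,\qquad h^0(\oh_C(n))=\phi(n)-1,
$$
and $\Sigma$ is the only surface of degree $n$ containing $C$.

Let $C_R\subset\PP^r_R$ be a lifting. By semicontinuity its generic fiber lies in a three-dimensional linear space. The closure of that space lifts $\PP^3$, and projection to the first four coordinates identifies it with $\PP^3_R$. By semicontinuity again, the generic fiber lies on a unique surface of degree $n$. Its closure $\Sigma_R$ contains $C_R$, and so lifts $\Sigma$. The line bundle $\oh_{\Sigma_R}(C_R)(-2n)$ extends $E$. Propositions \ref{NL} and \ref{lines} now give a solution.

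(d) Before choosing $\Sigma$, enlarge $A$ by general lines, each meeting just one line of $B$, until no two lines of $B$ meet the same number of lines of $A$. An automorphism of $\overline K$ over $K_0$ preserves the generic fiber of $C_R$, hence $\tilde\Sigma$ and $\tilde E$. By the uniqueness in Proposition \ref{NL} it preserves $\tilde A$ and $\tilde B$, and therefore each line of $\tilde B$. So these lines are defined over $K_0$, and Proposition \ref{lines} completes the proof. \qed

\section{Enumerative Consequences}\label{enum}

In this section we compare the counts in different characteristics and prove the theorems of the introduction.

\subsection{Counting with multiplicity}\label{count}

Let $Z$ be a component of $P_k$. Let $Z^{(t)}$ be the $t$-fold fiber power of the universal curve over $Z$, and let $h_i$ be the pullback of the hyperplane class by the $i$th point. Define
$$
N_c(Z)=\int_{Z^{(t)}}h_1^{c_1}\cdots h_t^{c_t},\qquad N_c(d,g;k)=N_c(\overline{U_k}).
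$$
Choose general linear spaces $\Delta_i$ of codimension $c_i$. By Kleiman's theorem, the pointed curves with $i$th point in $\Delta_i$ for all $i$ form a finite scheme, lying over any prescribed dense open subset of $Z$. Hence $N_c(Z)\ge0$, with strict inequality exactly when some member of $Z$ meets all the $\Delta_i$.

Since $U_k$ is smooth, $N_c(d,g;k)$ is the length of this finite scheme. In characteristic zero the scheme is reduced. Moreover a general $\Delta_i$ through a point of a curve meets the curve nowhere else, so $N_c(d,g;\CC)$ is the actual number of curves.

\begin{pr}\label{compare}
Let $Z_1,\dots,Z_\nu$ be the components of $P_k$ other than $\overline{U_k}$, with multiplicities $\mu_1,\dots,\mu_\nu$. Then
$$
N_c(d,g;\CC)=N_c(d,g;k)+\sum\mu_iN_c(Z_i).
$$
\end{pr}

\begin{proof}
The fiber power $P^{(t)}$ is flat over $P$, hence flat and projective over $\ZZ$. So the intersection number is the same on all its fibers. The cycle of the fiber over $k$ is the flat pullback of $[\overline{U_k}]+\sum\mu_i[Z_i]$.
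\end{proof}

\begin{lm}\label{meet}
Let $Z\subset\Hilb_k$ be a locally closed subvariety of dimension at least $j$, parametrizing reduced curves. Let $V_1,\dots,V_j\subset\PP^r$ be subvarieties of codimension $2$. For general $\gamma_i\in GL_{r+1}$, some member of $Z$ meets every $\gamma_iV_i$.
\end{lm}

\begin{proof}
We may assume that $\dim Z=j\ge1$. By induction it suffices to show that the members meeting $\gamma_1V_1$ form a family of dimension at least $j-1$.

A curve has only finitely many reduced subcurves. So some component $\Gamma$ of the universal curve over $Z$ has image of dimension at least $2$ in $\PP^r$. By flatness, $\dim\Gamma=j+1$. The pairs $(x,\gamma)\in\Gamma\times GL_{r+1}$ with $x$ mapping into $\gamma V_1$ form an irreducible variety of dimension $\dim GL_{r+1}+j-1$. It dominates $GL_{r+1}$ by Kleiman's theorem. Its map to $Z\times GL_{r+1}$ is generically finite, because a general translate of $V_1$ through a point of a curve contains no component of that curve. The general fiber of its image over $GL_{r+1}$ is the required family.
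\end{proof}

\subsection{Characteristic $p$}

Let $k=\Fb$. Apply Theorem \ref{core} to the system of Subsubsection \ref{chain}, which has size at most $4\log_2p+1$. We obtain a family $\cf$ with $d_0<g_0=O((\log p)^6)$, no member of which lifts to characteristic zero in $\PP^r$. Let $S$ be a component of the scheme of smooth curves in $\PP^r_k$ containing $\cf$. For a suitable $\kappa$ depending only on $r$, condition \eqref{range} implies \eqref{large}. By Theorem \ref{deg}(b), $Y=Y_m(S)$ is then an extra component of $P_k$.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{compare}, it is enough to show that $N_c(Y)>0$. If every $c_i$ is $2$, this is Lemma \ref{meet}.

Let $r=3$. We first show that a member of $Y$ passes through $2d$ general points. We have $\dim S=4d_0+m$. By Theorem \ref{core}(b), the members of $S$ through $2d_0$ general points form a family of dimension $m$. For $1\le i\le m$ we have $d_i\ge\delta>6$, so B4 gives a tail $C(i)$ through $2d_i$ general points. Move each tail, together with its points, by a general element of $GL_4$. By Lemma \ref{meet}, some member of our $m$-dimensional family meets all $m$ translated tails.

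The $2d$-tuples of points obtained in this way are dense in $(\PP^3)^{2d}$. So the variety of points of $F_m$, with $2d_i$ points marked on $C(i)$ for $0\le i\le m$, dominates $(\PP^3)^{2d}$. This variety is irreducible by Lemma \ref{dim}. Hence its open subset over $F_m^\circ$ also dominates.

For $r=3$, the conditions $c$ consist of $v\le2d$ points and $4d-2v$ lines. By what we have shown, the curves from $F_m^\circ$ through $v$ general points form a family of dimension at least $4d-2v$. By Lemma \ref{meet}, one of them meets all the lines.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nosmooth}]
Suppose that $\cx$ exists. After base change we may assume that $R$ is complete, with algebraically closed residue field $k'\supset\Fb$. The special fiber $\cx_{k'}$ is smooth, and it is connected by [DM], Theorem 4.17. So it is irreducible.

Both $\cx$ and $P_R$ are proper and flat over $R$, and their generic fibers have the same image in the space of Chow forms. Hence they have the same image, and $\ch(P_{k'})$ is irreducible, of dimension at most $e$. But it contains two disjoint constructible subsets of dimension $e$: the Chow forms of the irreducible curves in $U_{k'}$, and those of the reducible curves coming from $F_m^\circ$. This is a contradiction.
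\end{proof}

\subsection{Pathological behavior in characteristic zero}

We now define $D_H$ precisely, working over $\Qb$. Let $H$ be a hyperplane. Let $W'\subset P^{(d)}$ be the closure of the set of $(X,p_1,\dots,p_d)$ with $X\in U$ transverse to $H$ and $X\cap H=\{p_1,\dots,p_d\}$. Let $W$ be the universal curve over $W'$, with extra point $q$. Then $D_H$ is the Cartier divisor $\{q\in H\}$ on $W$. It has pure dimension $e=\dim W'$.

In [V1] the closure is taken among stable maps. The choice does not matter for Theorem \ref{wild}, since the two spaces have the same image under the map recording the Chow form and the marked points.

\begin{proof}[Proof of Theorem \ref{wild}]
Let $V$ be defined over the number field $F$, and embed $\Qb(V)$ in $\CC$ over $\Qb$. Choose a finitely generated ring $O$ with fraction field $F(V)$. Write its defining relations as equalities between polynomials with nonnegative integer coefficients. Evaluating these polynomials one operation at a time gives a system over $\CC$. Any solution of it defines a ring homomorphism from $O$ that lifts the inclusion. Let $C$ be a member of the corresponding family $\cf$, chosen to satisfy Theorem \ref{core}(d).

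Let $Z$ be a variety over $\Qb$, and suppose that a curve over $K_0=\Qb(Z)$ specializes to $C$ in $\Hilb_{\Qb}$. We claim that $Z$ dominates $V$. Realize the specialization by a lifting over a $\Qb$-algebra $R$. Theorem \ref{core} gives a homomorphism $O\to K_0$ lifting the inclusion $O\subset\CC$. It is therefore injective, and its extension to $F(V)$ is the identity on $F$. So $\Qb(V)$ embeds in $\Qb(Z)$, as claimed.

Let $S$ be a component over $\Qb$ of the scheme of smooth curves, with $C\in S(\CC)$, and assume \eqref{large}.

(a) Take $Z=Y_{m+1}(S)$, which is a divisor by Theorem \ref{deg}(a). It is enumeratively meaningful because its general member is a reduced curve. The core of its generic member is the only component of degree $d_0$, since $d_0<\delta$. So the core is defined over $\Qb(Z)$. It is the generic member of $S$, hence specializes to $C$, and the claim applies.

(b) Since $r\ge4$, we may assume that $H\supset\PP^3$. By Lemma \ref{dim} and Theorem \ref{deg}(a), there is a curve $X\in P(\CC)$ coming from $F_{m+1}^\circ$ with core $C$. Its tails are nondegenerate, so $C$ is its only component in $H$. Choose a point $(X,p_1,\dots,p_d)$ of $W'$, and a point $q\in C$ different from the $p_i$. Let $Z$ be a component of $D_H$ through the resulting point of $W$.

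A component of $D_H$ that is generically finite over its image in $W'$ dominates a component of $W'$, and so lies in one of the sections $q=p_i$. The component $Z$ lies in none of them. Hence the curve over the generic point of $Z$ has a component $C'$ contained in $H$.

Specialize this curve to $X$. The limit of $C'$ contains $C$ and no tail, so no node of $X$ is smoothed. Thus $C'$ specializes to $C$ and is the only component in $H$. It is therefore defined over $\Qb(Z)$, and $Z$ dominates $V$ by the claim. The general curve of $Z$ is reduced, so $Z$ is enumeratively meaningful.
\end{proof}

\subsection{Further questions}

The proof of Theorem \ref{main} uses only the size of a system that forces $p=0$. For a Mersenne prime, repeated squaring gives a system of size $O(\log\log p)$. So for such primes $\log p$ may be replaced by $\log\log p$ in \eqref{range}.

Our results do not compute $N_c(d,g;\CC)$, and they do not exclude a recursion in each fixed genus. They show that any such recursion must fail at a set of primes that grows very quickly with the genus. The constants obtained here are enormous. It would be interesting to know the smallest genus in which some count of space curves depends on the characteristic, and whether this can happen when $\rho=0$, for example for canonical curves.

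\end{document}
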